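\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem*{thmbis}{Theorem A\textsuperscript{bis}}
\newtheorem*{prob}{Problem}

\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\HHI}{\mathbf{H}^{\infty}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\se}{\subseteq}
\newcommand{\inv}{^{-1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Aut}{\mathrm{Aut}}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\gap}{gap}
\newcommand{\Abis}{Theorem~A\textsuperscript{bis}}

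\title[Convex cocompact actions in infinite dimension]{Measured walls and convex cocompact actions on the infinite-dimensional hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We characterise the groups that act convex cocompactly on the infinite-dimensional real hyperbolic space. They are the Gromov-hyperbolic groups that act geometrically on a median space whose balls meet a finite measure of walls.

The proof exponentiates a wall distance into a kernel of hyperbolic type, with an error of second order. It uses no finite quotients and applies equally to non-discrete groups, such as the full automorphism groups of hyperbolic cube complexes and of right-angled hyperbolic buildings.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Context}
Gromov~\cite[\S6.A]{Gro} proposed the infinite-dimensional real hyperbolic space $\HHI$ as a place to look for group actions. Two families of spaces are known to map into $\HHI$ together with all their symmetries, and in both cases the reason is a formula. On a tree, $e^{td}$ is a \emph{kernel of hyperbolic type} for every $t>0$, by Burger--Iozzi--Monod~\cite{BIM}. On a real hyperbolic space, $(\cosh d)^t$ is one for $0<t\le 1$, by Monod--Py~\cite{MP19}.

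An action of a finitely generated group on $\HHI$ is \emph{convex cocompact} if its orbit maps are quasi-isometric embeddings. The group then acts properly and cocompactly on a locally compact convex subset, see~\cite[\S12.2]{DSU} and~\cite{Xu}. It must be Gromov-hyperbolic, but this is not sufficient. Infinite Kazhdan groups are excluded, and so are the uniform lattices of $\mathbf{PU}(1,n)$ for $n\geq 2$, by Delzant--Py~\cite{DP}.

In finite dimensions, Wise suggested that the missing condition is the existence of enough walls. He conjectured that convex cocompact subgroups of $\mathbf{PO}(1,n)$ are cubulated, and he asked whether, conversely, every cubulated hyperbolic group is such a subgroup for some $n$ \cite[13.52 and 13.53]{Wise}. Bourdon~\cite{Bou}, Kapovich~\cite{Kap} and Desgroseilliers--Haglund~\cite{DH} proved the converse for groups acting on certain polygonal complexes. Douba, Fl\'echelles, Weisman and Zhu~\cite{DFWZ} obtained Anosov representations, in higher rank, for all cubulated hyperbolic groups. In infinite dimensions, Xu~\cite{Xu} showed that convex cocompactness is an open condition. Duchesne--Simon~\cite{DS} constructed a compact space of all actions on $\HHI$; they leave open the description of its convex cocompact part, and they ask for which metric spaces some $e^{td}$ is of hyperbolic type.

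\medskip
We address three questions.
\begin{itemize}
\item Which groups act convex cocompactly on $\HHI$?
\item Which length spectra do these actions have, up to scale and approximation?
\item What becomes of the kernel $e^{td}$ when a tree is replaced by a space whose walls cross?
\end{itemize}

It turns out that both directions of Wise's proposal hold in $\HHI$, provided that walls are measured instead of counted. The kernel $e^{td}$ is not of hyperbolic type even on the four vertices of a square, where it has signature $(2,2)$. However, in a Gromov-hyperbolic space of bounded geometry it can be repaired, equivariantly, by changing the exponent by a term of order $t^2$.

\subsection{Formal statements}
A metric space is \emph{median} if for any three points there is a unique point lying between each two of them. Such a space carries a canonical measure on its convex walls, for which the distance between two points is the measure of the walls separating them~\cite[\S5]{CDH}. The \emph{width} of a finite subset is the measure of the walls that cut it. We say that the space has \emph{finite local width} if, for each $r$, the finite subsets of diameter at most $r$ have bounded width. This is a form of the $\mu$-local finiteness of Chatterji--Dru\c{t}u~\cite{CD}. For the vertex set of a CAT(0) cube complex, it means bounded valency.

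\begin{ithm}\label{thm:A}
A finitely generated group acts convex cocompactly on $\HHI$ if and only if it is Gromov-hyperbolic and has a proper cobounded isometric action on a median space of finite local width.
\end{ithm}

Neither discreteness nor cocompactness plays a role in the proof. Let $X$ be a connected Gromov-hyperbolic graph of bounded valency, identified with its vertex set and with distance $|x-y|$. Let $G$ be any group acting on $X$ by automorphisms.

A \emph{wall} is a subset $h\se X$ other than $\varnothing$ and $X$. The walls form a locally compact subspace $\W$ of $\{0,1\}^X$. We denote by $\partial h$ the set of endpoints of the edges that leave $h$, and by $Y_h$ the union of all geodesics with both ends in $\partial h$. A \emph{wall measure} is a Borel measure $\mu$ on $\W$ such that
$$\|\mu\| := \sup_{x\in X}\ \mu\{h : x\in Y_h\} <\infty.$$
Let $\W(x,y)$ be the set of walls separating $x$ from $y$, and put $d_\mu(x,y)=\mu(\W(x,y))$. We call $\mu$ \emph{filling} if $d_\mu(x,y)\to\infty$ as $|x-y|\to\infty$. These are measured walls in the sense of~\cite{CMV}, subject to a quasiconvexity condition. They generalise geodesic currents on surfaces, as do the co-geodesic currents of Brody--Reyes~\cite{BR}.

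\begin{thmbis}
The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item There are an isometric $G$-action on $\HHI$ and an equivariant quasi-isometric embedding $X\to\HHI$.
\item There is a filling $G$-invariant wall measure on $X$.
\item There is a $G$-equivariant quasi-isometry from $X$ to a median space of finite local width on which $G$ acts by isometries.
\end{enumerate}
\end{thmbis}

The main implication is (ii)$\Rightarrow$(i). It follows from the next statement, in which $\mu$ need not be filling.

\begin{ithm}\label{thm:B}
There is a constant $C$, depending only on the hyperbolicity constant and the valency of $X$, with the following property. For every $G$-invariant wall measure $\mu$ and every $t>0$ with $Ct\|\mu\|\le 1$, there are an isometric $G$-action $\varrho_t$ on $\HHI$ and an equivariant map $f_t\colon X\to\HHI$ such that
$$\Big|\log\cosh d\big(f_t(x),f_t(y)\big) - t\,d_\mu(x,y)\Big| \le C\,t^2\,\|\mu\|^2\,|x-y| \qquad(\forall\,x,y\in X).$$
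The action is continuous for every group topology in which the vertex stabilisers are open.
\end{ithm}

In the opposite direction there is no error term.

\begin{ithm}\label{thm:C}
For every $G$-equivariant quasi-isometric embedding $f\colon X\to\HHI$ there is a $G$-invariant wall measure $\mu$ with $d_\mu(x,y)=d(f(x),f(y))$ for all $x,y$.
\end{ithm}

A first consequence extends the embeddings of~\cite{BIM} from locally finite trees to all dimensions.

\begin{icor}\label{cor:cube}
Let $X$ be the $1$-skeleton of a Gromov-hyperbolic {\upshape CAT(0)} cube complex of bounded valency. For all small $t>0$ there are a continuous action of the full group $\Aut(X)$ on $\HHI$ and an equivariant map $f_t\colon X\to \HHI$ with
$$\cosh d\big(f_t(x),f_t(y)\big)=e^{(t+O(t^2))|x-y|}.$$
\end{icor}

This applies to the Davis realisation of a right-angled building of bounded thickness and hyperbolic type, and so to non-discrete simple groups such as those of~\cite{HP}. In the discrete case, it shows that cubulated hyperbolic groups act convex cocompactly on $\HHI$.

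Actions on $\HHI$ can be neither added nor induced, since both operations raise the index of the quadratic form. Wall measures, on the other hand, can be added and averaged. This gives the next two results. We write $\ell_\varrho(\gamma)$ for the translation length of $\varrho(\gamma)$, and $\ell_\mu(\gamma)=\lim_n d_\mu(x,\gamma^n x)/n$.

\begin{icor}\label{cor:lattice}
Let $\Gamma$ be a uniform lattice in a totally disconnected locally compact group $G$. If $\Gamma$ acts convex cocompactly on $\HHI$, then $G$ has a continuous action on $\HHI$ whose orbit maps are quasi-isometric embeddings. Hence every uniform lattice of $G$ acts convex cocompactly on $\HHI$. In particular, this property is a commensurability invariant.
\end{icor}

\begin{icor}\label{cor:cone}
Let $\Gamma$ be a hyperbolic group. Give the set of length functions on $\Gamma$ the topology of uniform convergence of ratios. The positive multiples of the functions $\ell_\varrho$, for $\varrho$ convex cocompact on $\HHI$, form a dense subset of the convex cone of all $\ell_\mu$, for $\mu$ a filling invariant wall measure on a Cayley graph.
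\end{icor}

Finally, a single wall is enough to produce an action, whether or not its stabiliser is separable.

\begin{icor}\label{cor:codim}
A non-elementary hyperbolic group with a quasiconvex subgroup of codimension one has a non-elementary action on $\HHI$.
\end{icor}

Here is the strategy for Theorem~\ref{thm:B}. We want to attach to each wall a space-like vector, and to cross the wall by the reflection in that vector. The result is independent of the path if crossing walls receive orthogonal vectors. Reflections are also the tool of~\cite{DH}; the difficulty is to keep the signature Lorentzian. We reduce this to finding an invariant kernel on $\W$ that is positive definite up to a diagonal term, equal to $1$ on crossing pairs, and small on distant pairs (Theorem~\ref{thm:K}). A wall typically crosses an infinite measure of other walls, so this kernel is not a small perturbation of the identity in any operator norm.

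We obtain the kernel from a flat connection on $X$. The connection is found by a Newton iteration, as in Kazhdan's work on $\varepsilon$-representations~\cite{Kaz}. The linearised equation is solved separately for each pair of walls, using a relative version of Mineyev's averaging argument for bounded cohomology~\cite{Min}.

The remaining implications are closer to known results. Theorem~\ref{thm:C} is a Gaussian limit of the Crofton formula~\cite{Rob}, and the issue there is the finiteness of $\|\mu\|$. The implication (ii)$\Rightarrow$(iii) is a variant of the theorem of~\cite{CD} that $\HH^n$ lies at finite distance from its median space.

\subsection{Further considerations}
Our actions are infinite-dimensional, and we prove nothing about Wise's questions in their original form. In particular we do not know whether measured walls give more discrete groups than counted walls do.

\begin{prob}
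Is there a finitely generated group that acts convex cocompactly on $\HHI$ and is not cubulated?
\end{prob}

The condition $\|\mu\|<\infty$ is used throughout the proof of Theorem~\ref{thm:B}. We do not know whether it can always be arranged.

\begin{prob}
Does Theorem~\ref{thm:A} hold without the condition on the width? More generally, if a hyperbolic group acts isometrically on $L^1$ with quasi-isometrically embedded orbits, does it act convex cocompactly on $\HHI$?
\end{prob}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Notation and preliminaries}
\subsection{Kernels of hyperbolic type}
Given a real Hilbert space $H$, we put on $\R\oplus H$ the form $B(s\oplus u,s'\oplus u')=ss'-\langle u,u'\rangle$. The associated hyperbolic space is the sheet $\{B(v,v)=1,\ s>0\}$, with $\cosh d=B$. It is $\HHI$ when $H$ is separable and infinite-dimensional.

A kernel on $X$ is of hyperbolic type if it has the form $\cosh d(f(x),f(y))$ for some map $f$ to a hyperbolic space. If such a kernel is $G$-invariant, then by~\cite[\S3]{MP19} we can choose $f$ to be equivariant for an isometric $G$-action and to have total image. That action is continuous if the vertex stabilisers are open. Since $X$ is countable, we can regard it as an action on $\HHI$, adding a trivial summand if necessary.

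\subsection{The graph}
Let $\Delta\geq 2$ bound the valency of $X$. Fix an integer $\delta\geq 1$ such that each vertex on a side of a geodesic triangle is within $\delta$ of a vertex on another side, and such that
$$|x-y|+|z-w|\le\max\big(|x-z|+|y-w|,\ |x-w|+|y-z|\big)+2\delta\qquad(\forall\, x,y,z,w).$$
Unless we say otherwise, $C$ and the constants implied by $O(\cdot)$ depend only on $\delta$ and $\Delta$, and they may change from line to line. A construction is \emph{natural} if it commutes with the automorphisms of $X$.

A subset $Z\se X$ is $\kappa$-quasiconvex if all geodesics with ends in $Z$ stay within $\kappa$ of $Z$. Let $\pi_Z(x)$ be the set of points of $Z$ nearest to $x$. We use two standard facts, with constants that also depend on $\kappa$; see e.g.~\cite[Ch.~10]{CDP}. Let $p\in\pi_Z(x)$ and $q\in\pi_Z(y)$.
\begin{enumerate}
\item[(Q1)] Every geodesic from $x$ to a point $z\in Z$ passes within $C$ of $p$. Hence $|x-z|\ge|x-p|+|p-z|-C$, and $\pi_Z(x)$ has diameter at most $C$.
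\item[(Q2)] If $|p-q|>C$, every geodesic $[x,y]$ passes within $C$ of both $p$ and $q$. Hence $|p-q|\le|x-y|+C$ in all cases.
\end{enumerate}

\subsection{Walls and their carriers}
The set $Y_h$ is connected and $2\delta$-quasiconvex. So is its closed $4\delta$-neighbourhood $A_h$, which we call the \emph{carrier} of $h$. We write
$$\pi_h=\pi_{A_h},\qquad W_x=\{h\in\W: x\in A_h\},\qquad \gap(h,k)=d(A_h,A_k).$$
For a wall measure $\mu$ we have $\mu(W_x)\le C\|\mu\|$.

\begin{lem}\label{lem:carrier}
Let $h,k$ be walls and $[x,y]$ a geodesic.
\begin{enumerate}[\upshape(i)]
\item Suppose that $x,y$ are within $s$ of $A_h$. A vertex $z\in[x,y]$ at distance at least $s+7\delta$ from both $x$ and $y$ lies in $A_h$. If $y\in Y_h$, the condition on $|z-y|$ is not needed.
\item If $p\in\pi_h(x)$ and $q\in\pi_h(y)$, then at least $|p-q|-C$ edges of $[x,y]$ have both ends in $A_h$.
\item If $A_h\cap A_k=\varnothing$, then some side of $h$ is disjoint from some side of $k$.
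\end{enumerate}
\end{lem}

\begin{proof}
(i) Take $x',y'\in Y_h$ nearest to $x,y$. The vertex $z$ is within $2\delta$ of $[x,x']\cup[x',y']\cup[y',y]$. The first and last segments have length at most $s+4\delta$, so $z$ is within $2\delta$ of $[x',y']$ and within $4\delta$ of $Y_h$. If $y\in Y_h$, there is no last segment.

(ii) This follows from (Q2) and (i).

(iii) The connected set $A_h$ avoids $\partial k$, so it avoids one side $k'$ of $k$. Likewise $A_k$ avoids one side $h'$ of $h$. Then $h'\cap k'$ meets neither $\partial h$ nor $\partial k$, so no edge leaves it. As $X$ is connected, $h'\cap k'$ is empty.
\end{proof}

Let $\mu$ be a wall measure. Then $d_\mu(x,y)\le\|\mu\|\,|x-y|$. If $y\in[x,z]$, a wall $h$ separating $y$ from both $x$ and $z$ has $y\in Y_h$, and therefore $d_\mu(x,z)\ge d_\mu(x,y)+d_\mu(y,z)-2\|\mu\|$. Subdividing a geodesic into long pieces, we see that for a filling $\mu$ there is $N$ with
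\begin{equation}\label{eq:filling}
d_\mu(x,y)\geq |x-y|/N-1\qquad(\forall\,x,y\in X).
\end{equation}

\subsection{Chains}\label{sec:chains}
For $A\se X$, let $\CC_j(A)$ be the real vector space with basis $A^{j+1}$, with the usual boundary $\partial$ and the $\ell^1$-norm. We write $\CC_j=\CC_j(X)$. Only degrees $j\le 3$ will matter.

The antisymmetrisation $\alt$ is a chain map of norm one. There is a natural bounded homotopy $\Pi_0$ with $\partial\Pi_0+\Pi_0\partial=\Id-\alt$ such that $\Pi_0\sigma$ involves only the vertices of the tuple $\sigma$. Indeed, one defines $\Pi_0\sigma$ inductively as the cone over $\sigma-\alt\sigma-\Pi_0\partial\sigma$ from the first vertex of $\sigma$.

A \emph{Markov operator} $M$ assigns to each vertex a finitely supported probability measure on $X$. It extends multilinearly to a chain map of norm one that commutes with $\alt$. The prism operator
$$\Pi_M(x_0,\dots,x_j)=\sum_{i=0}^j(-1)^i(Mx_0,\dots,Mx_i,x_i,\dots,x_j)$$
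satisfies $\partial\Pi_M+\Pi_M\partial=\Id-M$. If $M$ fixes all vertices of $\sigma$, then $\alt\Pi_M\sigma=0$. For $j\ge1$ we can subtract $Mx_0$ from $Mx_1$ under $\alt$, which gives
\begin{equation}\label{eq:alt}
\|\alt M(x_0,\dots,x_j)\|\le\|Mx_1-Mx_0\|.
\end{equation}

A tuple is \emph{small} if its diameter is at most $14\delta$, and a chain is small if it is a combination of small tuples. The small sets are the simplices of a Rips complex.

\begin{lem}\label{lem:rips}
This Rips complex is contractible. There is a natural chain map $\psi$ from chains to small chains that fixes the small chains and preserves $\CC_*(A_h)$ for every wall $h$. For a tuple $\sigma$ of diameter at most $r$, the chain $\psi\sigma$ involves only vertices within $r$ of $\sigma$, and its norm is bounded in terms of $r,\delta,\Delta$.
\end{lem}

\begin{proof}
Call $A\se X$ \emph{convex} if, for every geodesic with ends in $A$, it contains all vertices at distance at least $7\delta$ from both ends. Balls and carriers are convex, and intersections of convex sets are convex.

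Rips's argument shows that the Rips complex of a finite non-empty convex set $A$ is contractible. Fix $o\in A$ and delete the vertices in order of decreasing distance from $o$. Suppose that $x$ is to be deleted and that $|x-o|>14\delta$. The vertex $x'\in[o,x]$ with $|x-x'|=7\delta$ is still present. By the four-point inequality, every remaining $y$ with $|x-y|\le14\delta$ has $|x'-y|\le 9\delta$. So deleting $x$ does not change the homotopy type. When no such $x$ is left, we have a cone with apex $o$. Applied to balls, this proves the first claim.

Let $[\sigma]$ be the intersection of all convex sets containing $\sigma$. If $\sigma$ is small, put $\psi\sigma=\sigma$. Otherwise, let $\psi\sigma$ be the small chain in $[\sigma]$ with boundary $\psi\partial\sigma$ that has least $\ell^2$-norm. The set $[\sigma]$ lies in a ball of radius $r$, so only finitely many configurations occur, and the norm is bounded.
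\end{proof}

\section{A contraction relative to two walls}
For $x\in X$, let $D_x(h,k)$ be the Hausdorff distance between $\pi_h(x)$ and $\pi_k(x)$. It measures how far apart the two walls are as seen from $x$. Each $D_x$ is a Borel pseudo-distance on $\W$, and
\begin{equation}\label{eq:D}
D_x(h,k)\ge\gap(h,k),\qquad |D_x(h,k)-D_y(h,k)|\le 2|x-y|+C.
\end{equation}

\begin{prop}\label{prop:contr}
To each pair of walls $(h,k)$ one can associate, naturally and in a Borel manner, linear maps $s=s^{hk}$ from small $j$-chains to small $(j+1)$-chains, for $j=1,2$, such that the following hold.
\begin{enumerate}[\upshape(a)]
\item For every small triple $\sigma$, we have $\sigma-\partial s\sigma-s\partial\sigma\in \CC_2(A_h)+\CC_2(A_k)$.
\item If $\sigma$ is a small pair in $A_h$, then $s\sigma\in\CC_2(A_h)$, and likewise for $k$.
\item If $\sigma$ is a small pair or triple with first vertex $x$, then $\|s\sigma\|\le C$, and every vertex $v$ occurring in $s\sigma$ satisfies $D_v(h,k)\ge D_x(h,k)-C$.
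\end{enumerate}
\end{prop}

\subsection{Flowing towards a quasiconvex set}
The next lemma adapts the averaging of~\cite{Min}. Its constants also depend on $\kappa$ and $r$.

\begin{lem}\label{lem:flow}
Fix integers $\kappa,r\ge 0$. To each non-empty $\kappa$-quasiconvex set $Z$ one can naturally associate a chain map $\Phi\colon\CC_*\to\CC_*(Z)$ of norm at most one, with alternating values, and a homotopy $S$ with $\partial S+S\partial=\alt-\Phi$, such that the following hold.

On $\CC_*(Z)$ we have $\Phi=\alt$ and $S=0$. Let $\sigma$ be a pair or triple of diameter at most $r$, and let $\zeta$ be a geodesic from its first vertex $x$ to a point $p\in\pi_Z(x)$. Then $\Phi\sigma$ involves only vertices within $C$ of $p$. Moreover $\|S\sigma\|\le C$, and $S\sigma$ involves only tuples of diameter at most $C$ that lie within $C$ of $\zeta$.
\end{lem}

\begin{proof}
Call $u(v)=d(v,Z)$ the level of $v$. For an integer $0\le l\le u(v)$ put
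$$F_l(v)=\{y: u(y)=l,\ |v-y|\le u(v)-l+4\delta\}.$$
This set is non-empty, and its diameter is bounded by an integer constant $C_0$ independent of $l$. Indeed, let $y\in F_l(v)$ and $q\in\pi_Z(v)$. By (Q1), $\pi_Z(y)$ is within $C$ of $q$, so $|v-y|+|y-q|\le|v-q|+C$. Hence $y$ is within $C$ of the point of level $l$ on $[v,q]$.

Put $\rho=\max(r,C_0)$ and $N=2\rho+\kappa+5\delta$. For $n\geq1$, the $n$th \emph{band} is the set $\{nN+N/2<u\le nN+3N/2\}$. The zeroth band is $\{0<u\le 3N/2\}$. Let $M_n$ be the Markov operator that sends each $v$ in the $n$th band to the uniform measure on $F_{nN}(v)$ and fixes all other vertices. Thus for $n\geq 1$ it moves the $n$th band into the band below. Put $M_{>n}=M_{n+1}M_{n+2}\cdots$, a product that is finite on each chain, and define
$$\Phi=M_0M_{>0}\alt,\qquad S=\sum_{n\geq 0}\alt\,\Pi_{M_n}M_{>n}\alt.$$
The sum is finite on each chain. It telescopes to give $\partial S+S\partial=\alt-\Phi$, and the claims on $\CC_*(Z)$ are clear.

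Let $y_n$ be the point of level $nN$ on $\zeta$. We claim that if $n\ge1$ and $v$ is in the $n$th band and within $\rho$ of $\zeta$, then $y_n\in F_{nN}(v)$. Take $v'\in\zeta$ within $\rho$ of $v$, and take $q\in\pi_Z(v)$. The point $y_n$ lies on $[v',p]\se\zeta$, so it is within $2\delta$ of $[v',v]\cup[v,q]\cup[q,p]$. The first segment has level greater than $nN+2\delta$, and the last has level at most $\kappa<nN-2\delta$. So $y_n$ is within $2\delta$ of $[v,q]$, which gives $|v-y_n|\le u(v)-nN+4\delta$ as claimed.

It follows that $M_nv$ is supported within $\rho$ of $y_n$, and that it gives $y_n$ a mass at least $\theta$, where $\theta>0$ is a constant. By induction, all vertices of $M_{>n}\sigma$ are within $\rho$ of $\zeta$, for every $n\ge0$.

Let $n_0$ be the highest band that meets $\sigma$. The terms of $S\sigma$ with $n>n_0$ vanish. For $n\le n_0$, all vertices of $M_{>n}\sigma$ have level within $2N$ of $nN$, so they are within $C$ of $y_n$. This proves the statements on supports.

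Finally, $\sigma$ meets at most two bands. After $M_{n_0}$ and $M_{n_0-1}$ have been applied, all vertices are at the same level. Each further $M_n$ with $n\ge1$ puts mass at least $\theta$ on a common point, and so it contracts the $\ell^1$-distance between the images of two vertices of $\sigma$ by the factor $1-\theta$. By~\eqref{eq:alt}, the $n$th term of $S\sigma$ has norm at most $C(1-\theta)^{n_0-n}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:contr}}
By Lemma~\ref{lem:carrier}(i), we have the following.
\begin{equation}\label{eq:meet}
\parbox{0.85\linewidth}{If $x,y$ are both within $s$ of $A_h$ and of $A_k$, and $|x-y|\geq 2s+14\delta$, then $A_h\cap A_k$ has a point at distance $s+7\delta$ from $x$.}
\end{equation}
If the carriers meet, put $\eta=\varnothing$. Otherwise, let $\eta=[a,b]$ be a shortest geodesic from $A_h$ to $A_k$. By~\eqref{eq:meet} there are finitely many choices for $\eta$. We construct $s$ for each choice and then take the average.

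The set $Z=A_h\cup\eta\cup A_k$ is $C$-quasiconvex. Let $\Phi,S$ be given by Lemma~\ref{lem:flow} for this set, with $r=14\delta$. There is a constant $C_1$ such that, for $\sigma$ small, the tuples in $\Phi\sigma$ have diameter at most $C_1$. Put $C_2=2C_1+14\delta$. We define a Markov operator $E$ that removes the tuples straddling different parts of $Z$.

Suppose first that $Y=A_h\cap A_k$ is non-empty. Let $E$ send each $v\in Z$ within $C_2$ of $Y$ to the uniform measure on $\pi_Y(v)$, and let it fix the other vertices. Consider a tuple in $Z$ of diameter at most $C_1$ that lies in neither carrier. Its vertices are within $C_1$ of both carriers, hence within $C_2$ of $Y$ by~\eqref{eq:meet}. So $E$ maps it into $\CC_*(Y)$.

Suppose now that the carriers are disjoint. Let $E$ send to $a$ the vertices of $A_h$ within $C_2$ of $a$, send to $b$ the vertices of $A_k$ within $C_2$ of $b$, and fix the other vertices. A vertex of $A_h$ within $C_1$ of $\eta$ is within $2C_1$ of $a$. A vertex of $A_h$ within $C_1$ of $A_k$ is within $C_2$ of $a$, by~\eqref{eq:meet}. The same holds for $A_k$ and $b$. So $E$ maps into $\CC_*(\eta)$ every tuple in $Z$ of diameter at most $C_1$ that lies in neither carrier.

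In both cases, $E$ and $\Pi_E$ preserve $\CC_*(A_h)$ and $\CC_*(A_k)$. For $\sigma$ small, the alternating chain $E\Phi\sigma$ lies in $\CC_*(A_h)+\CC_*(\eta)+\CC_*(A_k)$. Since $\eta$ meets each carrier in at most one vertex, in degrees one and two this chain has a well-defined component $\Psi\sigma$ in $\CC_*(\eta)$. We have $\partial\Psi\sigma=\Psi\partial\sigma$ for triples.

Apply Lemma~\ref{lem:flow} to the graph $\eta$, its subset $\{a\}$ and $r=C_1+2C_2$, and call the resulting homotopy $S_\eta$. A point supports no alternating chain of positive degree, so $\partial S_\eta+S_\eta\partial$ is the identity on alternating $2$-chains in $\eta$. Now define
$$s=\psi\circ\big(\Pi_0+S+\Pi_E\Phi+S_\eta\Psi\big),$$
where the last term is omitted if $\eta=\varnothing$. Adding the four homotopy identities, we find for a small triple $\sigma$ that
$$\sigma-\partial s\sigma-s\partial\sigma=\psi(E\Phi\sigma-\Psi\sigma).$$
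This proves (a). If $\sigma$ lies in one carrier, then $S\sigma=0$ and $\Psi\sigma=0$, and (b) follows.

The norm bound in (c) holds because each of the four terms has bounded norm and involves only tuples of bounded diameter. Let $\zeta$ and $p$ be as in Lemma~\ref{lem:flow}. No edge of $\zeta$ lies in $Z$, so Lemma~\ref{lem:carrier}(ii) gives $D_v(h,k)=D_x(h,k)+O(1)$ for $v\in\zeta$. The first three terms are supported within $C$ of $\zeta$, and~\eqref{eq:D} gives (c) for them. If $\Psi\sigma\ne0$, then $p$ is within $C$ of some $v\in\eta$. Since $a\in\pi_h(v)$ and $b\in\pi_k(v)$, we get $D_x(h,k)\le\gap(h,k)+C$. In that case the inequality in (c) holds for every vertex of $X$.

After averaging over $\eta$, the construction involves no choice. For a given $\sigma$, it depends only on the finite set of geodesics $\eta$ and on the traces of the carriers on a ball around $x$ of radius $d(x,Z)+\gap(h,k)+C$. Hence it is natural and Borel.\qed

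\section{A kernel on the space of walls}
In this section and the next, $\nu$ is a $G$-invariant Borel measure on $\W$ with
$$\nu(W_x)\le c\qquad(\forall\,x\in X).$$
The number $c\le 1$ is assumed to be sufficiently small in terms of $\delta$ and $\Delta$. Let $L^2_0$ be the space of functions in $L^2(\W,\nu)$ that vanish outside finitely many sets $W_x$.

\begin{thm}\label{thm:K}
There is a $G$-invariant symmetric Borel function $K\colon\W\times\W\to\R$ such that
\begin{enumerate}[\upshape(i)]
\item $K(h,k)=1$ whenever $A_h\cap A_k\neq\varnothing$;
\item $|K(h,k)|\le C\big(c+(6\Delta)^{-\gap(h,k)}\big)$ for all $h,k$;
\item $\int \varphi^2\,d\nu+\iint K(h,k)\varphi(h)\varphi(k)\,d\nu(h)\,d\nu(k)\geq0$ for all $\varphi\in L^2_0$.
\end{enumerate}
\end{thm}

\subsection{An algebra of kernels}
Put $\Theta(n)=(6\Delta)^{-n}(1+n)^{-2}$. Let $\cA$ be the Banach space of everywhere defined Borel functions $a$ on $\W\times\W$ for which
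$$\|a\|_x=\sup_{h,k}\ |a(h,k)|\big/\Theta\big(D_x(h,k)\big)$$
is finite. By~\eqref{eq:D} this space does not depend on $x$, and $\|a\|_y\le C\|a\|_x$ if $(x,y)$ is small. We write $a^*(h,k)=a(k,h)$ and $(aa')(h,k)=\int a(h,m)a'(m,k)\,d\nu(m)$.

\begin{lem}\label{lem:algebra}
We have $\|aa'\|_x\le Cc\,\|a\|_x\|a'\|_x$. Moreover, for all $x$ and $h$,
\begin{equation}\label{eq:schur}
\int e^{D_x(h,m)}\,\Theta\big(D_x(h,m)\big)\,d\nu(m)\le Cc.
\end{equation}
\end{lem}

\begin{proof}
The sets $\{m: v\in\pi_m(x)\}\se W_v$, for $v\in X$, cover $\W$, and each has measure at most $c$. On such a set, $D_x(h,m)=|p-v|+O(1)$ for $p\in\pi_h(x)$. At most $\Delta^j$ vertices are at distance $j$ from $p$, and~\eqref{eq:schur} follows.

For the first claim, it is likewise enough to show that $\sum_v\Theta(|p-v|)\Theta(|v-q|)\le C\Theta(n)$, where $n=|p-q|$. Suppose that $v$ is at distance $j$ from a geodesic $[p,q]$ and that the $i$th vertex of this geodesic is nearest to $v$. By (Q1), $|p-v|\ge i+j-C$ and $|v-q|\ge n-i+j-C$. So the sum is at most
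$$C\sum_{i=0}^n\Theta(i)\Theta(n-i)\sum_{j\ge0}\Delta^j(6\Delta)^{-2j}\le C\Theta(n).\qedhere$$
\end{proof}

We adjoin a formal unit $I$ to the algebra $\cA$. By~\eqref{eq:schur} and Schur's test, the resulting algebra acts on $L^2(\W,\nu)$ by bounded operators.

Let $e_x$ be the indicator function of $W_x$. For $(x,y)$ small, the kernel $(e_x\otimes e_y)(h,k)=e_x(h)e_y(k)$ has $\|e_x\otimes e_y\|_x\le C$. We put
$$Q_x=I+e_x\otimes e_x,\qquad\text{so that}\qquad Q_x\inv=I-\frac{e_x\otimes e_x}{1+\nu(W_x)}.$$
The positive form $Q_x$ is the solution that we want on $W_x\times W_x$. The task is to glue these forms together.

\subsection{A flat connection}
A \emph{$j$-cochain} is a $G$-equivariant family of elements of $\cA$, indexed by the small $(j+1)$-tuples, that has finite norm $\|\omega\|=\sup\|\omega_{x_0\dots x_j}\|_{x_0}$. The usual coboundary is denoted by $d$. A $1$-cochain $a$ is \emph{admissible} if $a_{yx}=a_{xy}^*$ and
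\begin{equation}\label{eq:adm}
a_{xy}(h,k)=e_x(h)\qquad\text{for all }h\in\W\text{ and }k\in W_x\cap W_y.
\end{equation}
For instance, $a_{xy}=e_x\otimes e_y$ is admissible. Given an admissible $a$, we put
$$L_{xy}=I+a_{xy},\qquad U_{xy}=Q_x\inv L_{xy}=I+u_{xy},\qquad \omega_{xyz}=L_{xy}Q_y\inv L_{yz}-L_{xz}.$$
We call the $2$-cochain $\omega=\omega(a)$ the \emph{curvature} of $a$. Since $u_{xy}=Q_x\inv(a_{xy}-e_x\otimes e_x)$, condition~\eqref{eq:adm} gives
\begin{equation}\label{eq:parallel}
u_{xy}(\cdot,k)=0\qquad\text{whenever }x,y\in A_k.
\end{equation}

\begin{prop}\label{prop:flat}
There is an admissible cochain $a$ with $\|a\|\le C$ and $\omega(a)=0$.
\end{prop}

\begin{proof}
Let $a$ be admissible, with curvature $\omega$. We record three properties of $\omega$.

First, $\omega_{zyx}=\omega_{xyz}^*$ and $\omega_{xyz}=a_{xy}-a_{xz}+L_{xy}u_{yz}$. By~\eqref{eq:adm} and~\eqref{eq:parallel}, it follows that $\omega_{xyz}(h,k)=0$ if $x,y,z$ all lie in $A_k$, and by symmetry also if they all lie in $A_h$.

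Secondly, expanding $L_{wx}U_{xy}U_{yz}$ in two ways gives the Bianchi identity
$$L_{wx}Q_x\inv\omega_{xyz}-\omega_{wyz}+\omega_{wxz}-\omega_{wxy}U_{yz}=0.$$
By Lemma~\ref{lem:algebra}, this implies
\begin{equation}\label{eq:bianchi}
\|d\omega\|\le Cc\,(1+\|a\|)\,\|\omega\|.
\end{equation}

Thirdly, $\omega_{xyz}$ is the sum of $(da)_{xyz}$, of a term independent of $a$, and of products with at least two factors in $\cA$. Hence for every admissible $a'$ we have
\begin{equation}\label{eq:linear}
\|\omega(a')-\omega(a)-d(a'-a)\|\le Cc\,(1+\|a\|+\|a'\|)\,\|a'-a\|.
\end{equation}

For fixed $h,k$, we regard $\omega(h,k)$ as a linear form on small $2$-chains. With $s^{hk}$ as in Proposition~\ref{prop:contr}, define
$$\alpha^0_{xy}(h,k)=\big\langle\omega(h,k),\,s^{hk}(x,y)\big\rangle.$$
This family is equivariant and Borel. By part (c) of the proposition, $\|\alpha^0\|\le C\|\omega\|$. By (b) and the first property of $\omega$, we have $\alpha^0_{xy}(h,k)=0$ if $x,y$ both lie in $A_h$ or both lie in $A_k$. By (a) and the same property, for every small triple $\sigma$ we have
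$$(d\alpha^0)_\sigma(h,k)=\omega_\sigma(h,k)-\big\langle(d\omega)(h,k),\,s^{hk}\sigma\big\rangle.$$
Using (c) again, we get $\|d\alpha^0-\omega\|\le C\|d\omega\|$. Since $\omega_{zyx}=\omega_{xyz}^*$, the cochain $\alpha_{xy}=\frac12\big(\alpha^0_{xy}+(\alpha^0_{yx})^*\big)$ has all these properties too. Therefore $a'=a-\alpha$ is admissible. By~\eqref{eq:bianchi} and~\eqref{eq:linear}, there is a constant $C_3$ such that
$$\|a'-a\|\le C_3\|\omega\|,\qquad\|\omega(a')\|\le C_3\,c\,\big(1+\|a\|+\|\omega\|\big)\|\omega\|.$$

We iterate, starting from $a_{xy}=e_x\otimes e_y$. We may assume that $C_3$ also bounds the norms of this cochain and of its curvature. Let $c$ be so small that $C_3c(1+2C_3+2C_3^2)\le\frac12$. By induction, the $n$th iterate has norm at most $C_3+2C_3^2$ and curvature of norm at most $2^{-n}C_3$. The iterates converge to the required cochain.
\end{proof}

\subsection{Construction of the kernel}
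Fix $a$ as in Proposition~\ref{prop:flat}. Then $U_{xy}U_{yz}=U_{xz}$ for all small triples, and $\|u_{xy}\|_x\le C$ for all small pairs. The idempotent $U_{xx}$ is invertible by Lemma~\ref{lem:algebra}, so it equals $I$. The Rips complex is simply connected. Hence $U$ extends uniquely to a family $U_{xy}=I+u_{xy}\in I+\cA$, defined for all $x,y\in X$ and satisfying $U_{xy}U_{yz}=U_{xz}$ for all triples. This family is $G$-equivariant. As carriers are connected,~\eqref{eq:parallel} holds for all pairs. We define $L_{xy}=I+a_{xy}=Q_xU_{xy}$ for all pairs as well.

For small pairs, the relation $L_{yx}=L_{xy}^*$ reads $U_{xy}^*Q_xU_{xy}=Q_y$. This identity then holds for all pairs. Fixing a vertex $o$, we obtain
\begin{equation}\label{eq:gram}
L_{xy}=U_{ox}^*\,Q_o\,U_{oy}\qquad(\forall\,x,y\in X).
\end{equation}
In particular $a_{yx}=a_{xy}^*$ for all pairs. We have $a_{xy'}=a_{xy}+L_{xy}u_{yy'}$, so by~\eqref{eq:parallel} the value $a_{xy}(h,k)$ does not depend on $y\in A_k$. By symmetry, it does not depend on $x\in A_h$. We define
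$$K(h,k)=a_{xy}(h,k)\qquad(x\in A_h,\ y\in A_k).$$
This function is symmetric, Borel and $G$-invariant. If the carriers meet, we can take $x=y$, and $L_{xx}=Q_x$ gives (i). For (iii), write $\varphi$ as a finite sum $\sum\varphi_x$ with $\varphi_x$ supported in $W_x$. By~\eqref{eq:gram}, the expression in (iii) is
$$\sum_{x,y}\langle\varphi_x,L_{xy}\varphi_y\rangle=\Big\langle Q_o\sum_xU_{ox}\varphi_x,\ \sum_xU_{ox}\varphi_x\Big\rangle\geq0.$$

\subsection{Decay of the kernel}
It remains to prove (ii) when $n=\gap(h,k)\geq1$. Let $z_0=y,\dots,z_n=x$ be a shortest geodesic from $A_k$ to $A_h$, and put $u_i=u_{z_{i+1}z_i}$ for $0\le i<n$. Then
\begin{equation}\label{eq:expand}
u_{xy}=\sum_{j\ge1}\ \sum_{i_1<\dots<i_j}u_{i_j}\cdots u_{i_1}.
\end{equation}
We need a bound that does not grow with $n$. It will come from~\eqref{eq:parallel}: a wall contributes nothing at step $i$ if its carrier contains the $i$th edge. Let $J_m$ be the set of indices $i$ such that $z_i,z_{i+1}$ do not both lie in $A_m$. Then $u_i(\cdot,m)=0$ unless $i\in J_m$. Define
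$$V_i(m)=\exp\big(n-i-d(x,\pi_m(z_i))\big).$$
We have $V_0(k)=1$, as well as the following estimates for all walls $m,m'$, all $h'\in W_x$ and all $i$:
\begin{align}
V_i(m')&\le e^{D_{z_i}(m',m)}\,V_i(m),\label{eq:V1}\\
\Theta\big(D_{z_i}(h',m)\big)&\le C\,V_i(m),\label{eq:V2}\\
\sum_{l\in J_m,\ l\geq i}V_l(m)&\le C\,V_i(m).\label{eq:V3}
\end{align}
The first is immediate. For the second, (Q1) shows that $\pi_{h'}(z_i)$ is within $n-i+C$ of $x$, so that $V_i(m)\geq\exp(-D_{z_i}(h',m)-C)$. For the third, Lemma~\ref{lem:carrier}(ii) shows that the distance from $\pi_m(z_i)$ to $\pi_m(z_l)$ is at most $C$ plus the number of indices in $[i,l)$ outside $J_m$. Hence $V_l(m)\le C\,V_i(m)\exp\big(-\#(J_m\cap[i,l))\big)$, and we sum a geometric series.

Fix $h'\in W_x$ and put
$$\phi_j(m,i)=\sum_{i\le i_1<\dots<i_j}\big(|u_{i_j}|\cdots|u_{i_1}|\big)(h',m).$$
By~\eqref{eq:V2} and~\eqref{eq:V3}, we have $\phi_1(m,i)\le CV_i(m)$. Suppose that $\phi_j(m,i)\le b_jV_i(m)$ for all $m,i$. Using~\eqref{eq:V1}, \eqref{eq:schur} and~\eqref{eq:V3} in turn, we get
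$$\phi_{j+1}(m,i)\le\sum_{l\in J_m,\ l\ge i}\int\phi_j(m',l)\,|u_l(m',m)|\,d\nu(m')\le Cc\,b_j\,V_i(m).$$
Therefore $\phi_j(k,0)\le C(Cc)^{j-1}$. For $c$ small, it follows that $|u_{xy}(h',k)|\le C$ for all $h'\in W_x$, and that the terms of~\eqref{eq:expand} with $j\geq2$ contribute $O(c)$ at $(h,k)$. By~\eqref{eq:D}, the terms with $j=1$ contribute at most $Cn\Theta(n)\le C(6\Delta)^{-n}$ there. Finally $k\notin W_x$, so the relation $L_{xy}=Q_xU_{xy}$ gives
$$K(h,k)=u_{xy}(h,k)+\int_{W_x}u_{xy}(h',k)\,d\nu(h').$$
The integral is $O(c)$. This completes the proof of Theorem~\ref{thm:K}.\qed

\section{From walls to kernels of hyperbolic type}
We now prove Theorem~\ref{thm:B}. Put $\nu=\frac t2\mu$, so that we can take $c=Ct\|\mu\|$. Let $K$ be given by Theorem~\ref{thm:K} and put $b=1-K$. The kernel $b$ is bounded, and it vanishes on pairs of walls whose carriers meet.

\subsection{Products of reflections}
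Let $H$ be the Hilbert space obtained by separating and completing $L^2_0$ for the form in Theorem~\ref{thm:K}(iii). Define $w\colon L^2_0\to\R\oplus H$ by $w\varphi=\big(\int\varphi\,d\nu\big)\oplus\varphi$, and let $p=1\oplus0$. Then
\begin{equation}\label{eq:lorentz}
-B(w\varphi,w\varphi')=\langle\varphi,\varphi'\rangle-\langle b\varphi,\varphi'\rangle,\qquad B(p,w\varphi)=\int\varphi\,d\nu,
\end{equation}
where the scalar products are those of $L^2(\W,\nu)$ and $b$ acts as an integral operator.

Fix $x,y\in X$. For $h\in\W(x,y)$, let $h^x$ and $h^y$ be the sides containing $x$ and $y$. For $h,k\in\W(x,y)$ with disjoint carriers, we write $h\prec k$ if $h^x\cap k^y=\varnothing$. By Lemma~\ref{lem:carrier}(iii), $h\prec k$ or $k\prec h$ holds for every such pair.

Choose a geodesic $z_0=x,\dots,z_n=y$, and let $\tau(h)$ be the least $i$ such that $h$ separates $z_i$ from $z_{i+1}$. If $h\prec k$, then $\tau(h)\le\tau(k)$, and equality would force the carriers to meet. So for walls with disjoint carriers, $h\prec k$ is equivalent to $\tau(h)<\tau(k)$. Put
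$$b^+(h,k)=b(h,k)\,\one_{h\prec k}=b(h,k)\,\one_{\tau(h)<\tau(k)}.$$
This kernel does not depend on the geodesic, it is nilpotent, and $b^++(b^+)^*=b$ on $\W(x,y)$.

For a Borel set $E\se\W(x,y)$, let $T_E$ be the invertible operator $\frac12-b^+$ on $L^2(E)$. Let $w_E$ be the restriction of $w$ to $L^2(E)$. It is bounded, and we define $w_E^\dagger\colon\R\oplus H\to L^2(E)$ by $\langle w_E^\dagger v,\varphi\rangle=-B(v,w_E\varphi)$. By~\eqref{eq:lorentz} we have $w_E^\dagger w_E=T_E+T_E^*$. We set
$$\Lambda_E=\Id-w_E\,T_E\inv\,w_E^\dagger.$$
When $E$ consists of finitely many atoms, this is the classical formula for an ordered product of reflections, see e.g.~\cite{How}. The identity $w_E^\dagger w_E=T_E+T_E^*$ shows directly that $\Lambda_E$ preserves $B$ and that its inverse is $\Id-w_E(T_E^*)\inv w_E^\dagger$. Thus exchanging $x$ and $y$ inverts $\Lambda_E$.

Suppose that $E=E_1\sqcup E_2$, and that $h\prec k$ whenever $h\in E_1$ and $k\in E_2$ have disjoint carriers. Then
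$$T_E=\begin{pmatrix}T_{E_1}&w_{E_1}^\dagger w_{E_2}\\0&T_{E_2}\end{pmatrix},$$
and inverting this triangular matrix gives $\Lambda_E=\Lambda_{E_1}\Lambda_{E_2}$. We write $\Lambda_{xy}$ for $\Lambda_{\W(x,y)}$.

\begin{lem}
We have $\Lambda_{xy}\Lambda_{yz}=\Lambda_{xz}$ for all $x,y,z\in X$.
\end{lem}

\begin{proof}
Let $E_x$ be the set of walls separating $x$ from both $y$ and $z$. The orders that it inherits from $\W(x,y)$ and from $\W(x,z)$ agree. Let $\Lambda^x$ be the corresponding operator, and define $E_y,E_z,\Lambda^y,\Lambda^z$ in the same way.

We have $\W(x,y)=E_x\sqcup E_y$. If $h\in E_x$ and $k\in E_y$, then $z\in k^x\cap h^y$, so $k\prec h$ is impossible. Hence $\Lambda_{xy}=\Lambda^x(\Lambda^y)\inv$. The same holds for the two other pairs, and the lemma follows.
\end{proof}

Fix a vertex $o$ and define $f(x)=\Lambda_{ox}p$. Then $B(f(x),f(x))=1$. Since $w_E^\dagger p=-\one$, we have
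\begin{equation}\label{eq:beta}
\beta(x,y):=B(f(x),f(y))=B(p,\Lambda_{xy}p)=1+\big\langle T_{\W(x,y)}\inv\one,\one\big\rangle.
\end{equation}
The right-hand side is $G$-invariant. We show next that it is positive and that
\begin{equation}\label{eq:growth}
\log\beta(x,y)=2\nu(\W(x,y))+O\big(c^2|x-y|\big).
\end{equation}
Positivity puts $f(X)$ on the upper sheet, so that $\beta$ is an invariant kernel of hyperbolic type. As $2\nu=t\mu$, Theorem~\ref{thm:B} then follows.

\subsection{Growth of the kernel}
We keep the geodesic $z_0,\dots,z_n$, with $n\ge1$. All walls below belong to $\W(x,y)$. Note that $\nu\{\tau=i\}\le\nu(W_{z_i})\le c$. Define $F$ by recursion on $\tau$, and then define $P_i$, by
$$F(k)=1+2\int_{\tau(h)<\tau(k)}b(h,k)F(h)\,d\nu(h),\qquad P_i=1+2\int_{\tau(h)<i}F(h)\,d\nu(h).$$
Then $T_{\W(x,y)}^*F=\frac12\one$, so~\eqref{eq:beta} gives $\beta(x,y)=P_n$.

Let $\tau_0(k)\le\tau(k)$ be the least $i$ with $z_i\in A_k$. Since $z_{\tau(k)}\in Y_k$, Lemma~\ref{lem:carrier}(i) shows that
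\begin{equation}\label{eq:ride}
z_i\in A_k\qquad\text{whenever}\qquad\tau_0(k)+7\delta\le i\le\tau(k).
\end{equation}

\begin{lem}\label{lem:F}
We have $F(k)=\big(1+O(c)\big)P_{\tau_0(k)}$ for every $k$, and this number is positive.
\end{lem}

\begin{proof}
We argue by induction on $i=\tau(k)$, assuming only that $0\le F(h)\le2P_{\tau_0(h)}$ whenever $\tau(h)<i$. For small $c$, the estimate that we prove restores this assumption. The assumption implies that $P_j\le P_{j+1}\le(1+4c)P_j$ for $j<i$, and that $F(h)\le 2P_{\tau(h)}$. With $l=\tau_0(k)$, we have
$$F(k)-P_l=-2\int_{\tau(h)<l}K(h,k)F(h)\,d\nu(h)+2\int_{l\le\tau(h)<i}b(h,k)F(h)\,d\nu(h).$$

In the second integral, $b(h,k)=0$ unless $\tau(h)<l+7\delta$, by~\eqref{eq:ride}. The remaining walls have measure at most $7\delta c$, and $F\le CP_l$ on them. So this integral is $O(c)P_l$.

For the first integral, we claim that $\gap(h,k)\geq d(z_l,A_h)-C$ when $\tau(h)<l$. Put $z=z_{\tau(h)}\in A_h$. No edge of $[z,z_l]$ lies in $A_k$, so $\pi_k(z)$ is within $C$ of $z_l$ by Lemma~\ref{lem:carrier}(ii). Take $q\in A_k$ with $d(q,A_h)=\gap(h,k)$. By (Q1), a geodesic $[z,q]$ passes within $C$ of $z_l$. It stays within $\gap(h,k)+3\delta$ of $A_h$, because $A_h$ is $2\delta$-quasiconvex. This proves the claim.

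By Theorem~\ref{thm:K}(ii), the first integral is therefore bounded in absolute value by
$$Cc\int_{\tau(h)<l}F\,d\nu+CP_l\int(6\Delta)^{-d(z_l,A_h)}\,d\nu(h)\le CcP_l+CcP_l\sum_{v\in X}(6\Delta)^{-|z_l-v|}.$$
This is $O(c)P_l$ as well.
\end{proof}

In particular $\beta(x,y)\geq1$. For $\tau(k)=i$ we have
$$1\geq P_{\tau_0(k)}/P_i\geq(1+4c)^{-(i-\tau_0(k))}\geq1-4c\,(i-\tau_0(k)).$$
Lemma~\ref{lem:F} now gives
$$\log\frac{P_{i+1}}{P_i}=2\nu\{\tau=i\}+O(c^2)+O(c)\int_{\tau(k)=i}\big(\tau(k)-\tau_0(k)\big)\,d\nu(k).$$
By~\eqref{eq:ride}, we have $\tau(k)-\tau_0(k)\le7\delta+\sum_{j=0}^ne_{z_j}(k)$. The integral of this function over $\W(x,y)$ is $O(cn)$. Summing over $i$, we obtain~\eqref{eq:growth}, and Theorem~\ref{thm:B} is proved.\qed

\section{From hyperbolic spaces to median spaces}
\subsection{Gaussian walls}
\begin{proof}[Proof of Theorem~\ref{thm:C}]
In this proof, constants may also depend on the quasi-isometry constants of $f$. Fix a vertex $o$ and choose coordinates in which $f(o)=1\oplus0$. If $f(x)=s\oplus u$, let $\bar f(x)=u/s$ be the corresponding point of the Klein model.

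The span of $\bar f(X)$ in $H$ has countable dimension. Let $g$ be the standard Gaussian random linear form on this span, so that $g(v)$ is centred with variance $\|v\|^2$. Independently, let $a\in\R$ be distributed according to the infinite measure $e^{a^2/2}\,da$. We define $\mu$ as the image of the product measure under
$$(a,g)\longmapsto\{x\in X: a+g(\bar f(x))>0\},$$
discarding the values $\varnothing$ and $X$.

Let $Z$ be a standard Gaussian variable and put $\theta=\|\bar f(y)\|=\tanh d(f(o),f(y))$. Then
$$d_\mu(o,y)=\mathbb{E}\int_0^{\theta|Z|}e^{a^2/2}\,da.$$
The derivative of this expression in $\theta$ is $\mathbb{E}\big(|Z|e^{\theta^2Z^2/2}\big)=\sqrt{2/\pi}\,(1-\theta^2)\inv$. Hence $d_\mu(o,y)=\sqrt{2/\pi}\ d(f(o),f(y))$.

Let $V$ be the span of $f(F)$ for a finite set $F\ni o$. On $V$, the linear form $s\oplus u\mapsto as+g(u)$ equals $B(\xi,\cdot)$ for a vector $\xi\in V$. This vector is distributed according to
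$$(2\pi)^{-(\dim V-1)/2}\,e^{B(\xi,\xi)/2}\,d\xi,$$
where $d\xi$ is the Lebesgue measure determined by $B$. This expression does not involve $o$ and is preserved by isometries. The cylinder sets $\{h:h\cap F=F'\}$ with $\varnothing\ne F'\subsetneq F$ have finite measure and determine $\mu$. So $\mu$ is independent of $o$ and is $G$-invariant. After a rescaling, it only remains to bound $\mu\{h:o\in Y_h\}$ uniformly in $o$.

Suppose that the wall $h$ defined by $(a,g)$ has $o\in[y,z]$ with $y,z\in\partial h$. The affine function $a+g$ vanishes at some point of the segment that joins $\bar f(y)$ to the image of a neighbour of $y$, and likewise for $z$. It then vanishes on the segment between these two points. By the Morse lemma, that segment passes within bounded hyperbolic distance of the origin. So there is a constant $\theta_0<1$ such that
$$|a|\le\Xi:=\sup\big\{|g(v)| : v\in\operatorname{conv}\bar f(X),\ \|v\|<\theta_0\big\}.$$

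If $y,y'$ are adjacent and $|o-y|=n$, then $\|\bar f(y)-\bar f(y')\|\le Ce^{-n/C}$. There are at most $\Delta^{n+1}$ such pairs. The expected maximum of $N\ge 2$ centred Gaussian variables of variance at most one, in absolute value, is $O(\sqrt{\log N})$. Summing along geodesics from $o$, we get
$$\mathbb{E}\,\Xi\le\mathbb{E}\sup_{x\in X}|g(\bar f(x))|\le C\sum_{n\geq0}e^{-n/C}\sqrt{n+1}\le C.$$
The Gaussian concentration inequality~\cite[Thm.~7.1]{Led} gives $\mathbb{P}(\Xi\geq\mathbb{E}\,\Xi+r)\le\exp(-r^2/2\theta_0^2)$ for $r\geq0$. Since $\theta_0<1$, we conclude that
$$\mu\{h:o\in Y_h\}\le\int e^{a^2/2}\,\mathbb{P}(\Xi\geq|a|)\,da\le C.\qedhere$$
\end{proof}

\subsection{Median spaces}
We denote the median of three points by $m(x,y,z)$. It is $1$-Lipschitz in each variable, and it is the point between $y$ and $z$ that is nearest to $x$; see~\cite[\S2]{CDH}.

\begin{prop}\label{prop:tomedian}
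Condition {\upshape(ii)} of \Abis\ implies condition {\upshape(iii)}.
\end{prop}

\begin{proof}
Let $\mu$ be a filling invariant wall measure. Constants may now depend on $\mu$. For $x\in X$, define $\varepsilon_x\colon\W\to\{0,1\}$ by $\varepsilon_x(h)=\one_{x\in h}$. Let $M$ be the set of functions generated by the $\varepsilon_x$ under pointwise majority of three, with $d(\sigma,\sigma')=\mu\{\sigma\ne\sigma'\}$. After we identify points at distance zero, $M$ is a median space on which $G$ acts by isometries. The map $x\mapsto\varepsilon_x$ is equivariant, and it is a quasi-isometric embedding by~\eqref{eq:filling}.

Each $\sigma\in M$ selects a side $h^\sigma$ of every wall $h$, namely $h$ if $\sigma(h)=1$ and its complement otherwise. Any two selected sides meet, since this holds for the $\varepsilon_x$ and is preserved by majorities. We claim that
\begin{equation}\label{eq:descend}
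d(\sigma,\varepsilon_p)\le d(\sigma,\varepsilon_x)-d_\mu(x,p)+C\qquad\text{if }x\notin h^\sigma\text{ and }p\in\pi_h(x).
\end{equation}
The inequality is an equality if we replace $C$ by $2\mu\{k\in\W(x,p):x\in k^\sigma\}$. Let $k$ be in this set and pick $v\in h^\sigma\cap k^\sigma$. A geodesic $[x,v]$ meets $A_h$, so (Q1) gives $|x-p|+|p-v|\le|x-v|+C$. The wall $k$ separates $p$ from both $x$ and $v$, so $\partial k$ contains points $q\in[x,p]$ and $q'\in[p,v]$. Then $|q-p|+|p-q'|\le|q-q'|+C$, and $p$ is within $C$ of $[q,q']\se Y_k$. The walls with this property have measure at most $C$, which proves the claim.

Given $\sigma$, choose $x$ that minimises $d(\sigma,\varepsilon_x)$ up to an error of $1$. By~\eqref{eq:descend} and~\eqref{eq:filling}, every wall on which $\sigma$ differs from $\varepsilon_x$ has its carrier within $C$ of $x$. Hence $d(\sigma,\varepsilon_x)\le C$, and $X\to M$ is a quasi-isometry.

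Finally, let $F\se M$ be finite of diameter at most $r$. It lies within $r+C$ of some $\varepsilon_x$. By~\eqref{eq:descend} and~\eqref{eq:filling} again, every wall on which some $\sigma\in F$ differs from $\varepsilon_x$ has its carrier within $C(r+1)$ of $x$. The measure of these walls is bounded in terms of $r$. It is at least the width of $F$, because the weights of the walls of the finite median space generated by $F$ are determined by its metric.
\end{proof}

We need one observation on a general median space. Let $y=y_0,\dots,y_n=z$ be a chain with steps of length at most $r$. Define $u_0=y$ and $u_i=m(u_{i-1},y_i,z)$. Then $u_n=z$, and $u_i$ lies between $u_{i-1}$ and $z$, so distances add up along the new chain. Moreover $u_{i-1}=m(u_{i-1},y_{i-1},z)$, whence $d(u_{i-1},u_i)\le r$. Thus:
\begin{equation}\label{eq:chain}
\parbox{0.85\linewidth}{Two points joined by a chain with steps at most $r$ are joined by such a chain along which distances are additive.}
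\end{equation}

\begin{prop}\label{prop:frommedian}
Condition {\upshape(iii)} of \Abis\ implies condition {\upshape(ii)}.
\end{prop}

\begin{proof}
Let $\phi\colon X\to M$ be the quasi-isometry, on which constants may now depend. Pull back the convex walls of $M$ by $\phi$, giving half of the weight to each side and discarding the trivial partitions. We obtain an invariant Borel measure $\mu$ on $\W$ with $d_\mu(x,y)=d(\phi(x),\phi(y))$. We must show that $\|\mu\|<\infty$.

Suppose that $x$ is within $2\delta+1$ of a geodesic $[y,z]$. By~\eqref{eq:chain}, there is an additive chain with bounded steps from $\phi(y)$ to $\phi(z)$. It corresponds to a quasi-geodesic in $X$, so by the Morse lemma it passes within $C$ of $\phi(x)$. Therefore $m(\phi(x),\phi(y),\phi(z))$ is within $C$ of $\phi(x)$. Let $F_x$ be the countable set of all these medians, as $y,z$ vary.

Let $h$ be pulled back from a convex wall of $M$, and suppose that $x\in Y_h$. Then $x$ is within $2\delta+1$ of a geodesic with both ends in $h$, and also of a geodesic with both ends outside $h$. By convexity, the two corresponding medians lie on different sides of the wall of $M$. So that wall cuts $F_x$. Since $F_x$ has bounded diameter and $M$ has finite local width, these walls have uniformly bounded measure.
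\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of \Abis]
Theorem~\ref{thm:C} gives (i)$\Rightarrow$(ii). Assume (ii). By~\eqref{eq:filling}, the error term in Theorem~\ref{thm:B} is dominated by the main term when $t$ is small. Since $0\le d-\log\cosh d\le\log2$, the map $f_t$ is then a quasi-isometric embedding, which gives (i). The equivalence of (ii) and (iii) is the content of Propositions~\ref{prop:tomedian} and~\ref{prop:frommedian}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
A group that embeds quasi-isometrically in $\HHI$ is hyperbolic. If a finitely generated group acts coboundedly on a median space, then any two points are joined by a chain with uniformly bounded steps. By~\eqref{eq:chain}, the space is geodesic at large scale. So if the action is also proper, the orbit maps are quasi-isometries by the \v{S}varc--Milnor lemma. The theorem is now \Abis\ for a Cayley graph.
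\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
Let $\mu$ give mass $\frac12$ to each half-space of the cube complex. For a half-space $h$, the set $\partial h$ is the vertex set of the union of the cubes crossed by its hyperplane, and it contains every geodesic between two of its points. Hence $Y_h=\partial h$ and $\|\mu\|\le\Delta$. Moreover $d_\mu(x,y)=|x-y|$, and Theorem~\ref{thm:B} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
Since $\Gamma$ is finitely generated, $G$ is compactly generated. Let $X$ be a Cayley--Abels graph of $G$, that is, a connected locally finite graph on which $G$ acts vertex-transitively with compact open stabilisers. Then $\Gamma$ acts properly and cocompactly on $X$, so $X$ is hyperbolic. Finite groups fix points in $\HHI$, so there is a $\Gamma$-equivariant quasi-isometric embedding $X\to\HHI$.

Let $\mu$ be the wall measure given by Theorem~\ref{thm:C}. Average its translates against the invariant probability measure on $G/\Gamma$. The average is $G$-invariant, has norm at most $\|\mu\|$, and satisfies the same bound~\eqref{eq:filling} as $\mu$. We conclude by Theorem~\ref{thm:B}. The last assertion of the corollary is the case where $G$ is discrete.
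\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cone}]
By Theorem~\ref{thm:C}, every positive multiple of an $\ell_\varrho$ is some $\ell_\mu$. Let $\ell_X$ be the stable translation length in the Cayley graph $X$. Theorem~\ref{thm:B} gives
\begin{equation}\label{eq:lengths}
|\ell_{\varrho_t}-t\,\ell_\mu|\le Ct^2\|\mu\|^2\,\ell_X.
\end{equation}
If $\mu$ is filling, then $\ell_X\le N\ell_\mu$ by~\eqref{eq:filling}. Hence $\ell_{\varrho_t}/(t\ell_\mu)\to1$ as $t\to0$, uniformly on the elements of infinite order.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:codim}]
Let $X$ be a Cayley graph of the group $\Gamma$ and let $\Sigma<\Gamma$ be the subgroup. Codimension one means that there is a $\Sigma$-invariant wall $h$ such that $\partial h$ lies in a bounded neighbourhood of $\Sigma$ but neither side of $h$ does. By quasiconvexity, $Y_h$ lies in a bounded neighbourhood of $\Sigma$ too. So the sum $\mu$ of the Dirac masses at $\gamma h$, for $\gamma\in\Gamma/\Sigma$, is an invariant wall measure.

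On each side of $h$, take geodesics from farther and farther points to their nearest points in $A_h$. Translate them by $\Sigma$ so that they end in a fixed finite set, and pass to a limit. We obtain two points of $\partial X$ outside the limit set of $\Sigma$. They have neighbourhoods $O^+$ and $O^-$ in $X\cup\partial X$, disjoint from that limit set, whose vertices lie on opposite sides of $h$.

Let $\Gamma_0$ be the finite index subgroup generated by the squares, and let $\Gamma_1=[\Gamma_0,\Gamma_0]$. This is an infinite normal subgroup, so it contains an element $\gamma$ of infinite order with one fixed point in $O^+$ and the other in $O^-$. The cosets $\gamma^j\Sigma$ are distinct. For all but boundedly many $j\in[0,n]$, the wall $\gamma^jh$ separates a given vertex $x$ from $\gamma^nx$. Hence $\ell_\mu(\gamma)\geq1$, and~\eqref{eq:lengths} gives $\ell_{\varrho_t}(\gamma)>0$ for small $t$.

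If $\varrho_t$ were elementary, then $\Gamma_0$ would fix a point of $\HHI$ or of its boundary. Then $\Gamma_1$ would fix a point or preserve a horosphere, and all its elements would have translation length zero. This is a contradiction.
\end{proof}

\end{document}
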